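\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=28mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\ai}{\mathfrak a}
\newcommand{\sa}{\mathfrak s}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ima}{Im}
\title{Exceptional eigenvalues of Weil--Petersson\\random surfaces with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We find the limit law of the eigenvalues in $(0,1/4]$ of a Weil--Petersson
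random hyperbolic surface with a fixed number $n$ of cusps, as the genus
$g$ tends to infinity. On the scale $g^{-2/3}$ below $1/4$ they converge
to an explicit rank-$n$ deformation of the Airy$_1$ process. In particular,
Selberg's bound $1/4$ holds with a probability that converges to a constant
$p_n>0$. Hence every large genus carries surfaces with $n$ cusps and no
exceptional eigenvalue. For large $n$ the bound typically fails, and the
limiting number of exceptional eigenvalues is asymptotic to $n/3$.
The proof uses the invariance of Weil--Petersson measure under twists
along long closed geodesics.
\end{abstract}

\section{Introduction}

A finite-area hyperbolic surface satisfies Selberg's bound if its Laplacian
has no eigenvalue in $(0,1/4)$. A Weil--Petersson random surface with few
cusps is known to satisfy it up to an error that tends to zero. We determine
what happens at $1/4$ itself.

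Write $\PP_{g,n}$ for the Weil--Petersson probability measure on the moduli
space of surfaces of genus $g$ with $n$ labelled cusps. For $t\ge0$ put
\[
 L=\bigl(\pi^2(g-1)\bigr)^{1/3},\qquad
 N_t(X)=\#\{\lambda\in\operatorname{Spec}_{L^2}(\Delta_X):
 0<\lambda\le\tfrac14-tL^{-2}\}.
\]
Eigenvalues are counted with multiplicity, whether cuspidal or residual.
We call those counted by $N_0$ \emph{exceptional}.

Let $\ai_1>\ai_2>\cdots$ be the Airy$_1$ process, the edge limit of the
Gaussian orthogonal ensemble. Almost surely $\ai_j\sim-(3\pi j/2)^{2/3}$.
Let $\xi_1,\xi_2,\ldots$ be independent standard Gaussian vectors in $\R^n$,
independent of this process. Define
\begin{align}
 \sa(\zeta)&=\lim_{y\to\infty}\Bigl[\sqrt{iy}+\sum_j
 \Bigl(\frac1{\ai_j-\zeta}-\frac1{\ai_j-iy}\Bigr)\Bigr],\label{i:s}\\
 M_n(\zeta)&=\sa(\zeta)I+\sum_j\frac{\xi_j\xi_j^{\mathsf T}-I}{\ai_j-\zeta},
 \label{i:M}\\
 \mathcal N_n(t)&=\#\{j:\ai_j>t\}+\ind\bigl(M_n(t)+\sqrt t\,I\bigr).\label{i:N}
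\end{align}
Here $\ind$ is the number of negative eigenvalues. The limit \eqref{i:s}
exists in probability, as the proof will show.

\begin{theorem}[Limit law of the exceptional eigenvalues]\label{thm:law}
Fix $n\ge1$ and $t_1,\ldots,t_k\ge0$. Under $\PP_{g,n}$, as $g\to\infty$,
the vector $(N_{t_i}(X))_{i\le k}$ converges in law to
$(\mathcal N_n(t_i))_{i\le k}$.
\end{theorem}

\begin{theorem}[Selberg's bound and the one-third law]\label{thm:third}
For every $n\ge1$ the limit
\[
 p_n=\lim_{g\to\infty}\PP_{g,n}\{N_0(X)=0\}
    =\PP\{\ai_1<0,\ M_n(0)\text{ is positive definite}\}
\]
exists and lies in $(0,1)$. The sequence $p_n$ is nonincreasing and tends
to zero. Moreover, for every $\epsilon>0$,
\begin{equation}\label{i:third}
 \lim_{n\to\infty}\lim_{g\to\infty}
 \PP_{g,n}\Bigl\{\Bigl|\frac{N_0(X)}n-\frac13\Bigr|>\epsilon\Bigr\}=0.
\end{equation}
\end{theorem}

Thus, for each $n$ and all large $g$, a positive proportion of the surfaces
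of type $(g,n)$ satisfy Selberg's bound. By a diagonal argument, the
one-third law also holds when $n=n(g)$ tends to infinity slowly enough.
We obtain no rate, and we do not treat a prescribed growth such as
$n=g^\alpha$.

\subsection{Relation to previous results}

For closed random surfaces, the gap of Mirzakhani \cite{Mir13} was improved
to $3/16-\epsilon$ in \cite{WX,LW} and to $1/4-\epsilon$ by Anantharaman and
Monk \cite{AM}. Hide, Macera and Thomas \cite{HMT} obtained a polynomial
error and predicted Tracy--Widom fluctuations. He, Sun and Wu \cite{HSW}
recently proved that the expected number of eigenvalues in $(0,1/4]$ tends
to $\E\#\{\ai_j\ge0\}=5/36+\sqrt3/(18\pi)$. This gives closed surfaces with
$\lambda_1>1/4$ in every large genus. Their theorem concerns the first
moment, and it is the closest earlier result to ours. We use it to exclude
eigenvalues far below the edge.

For surfaces with cusps, uniform gaps were found in \cite{Hide,SW,HWX}.
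G.~Huang \cite{Huang} proved that the gap tends to $1/4$ when
$n=o(\sqrt g)$. He, Hide, Macera, Thomas, Wu and Zhang \cite{HHMTWZ} proved
this with error $((1+n^2)/g)^c$. These estimates do not decide whether
exceptional eigenvalues are present. Theorem~\ref{thm:law} shows that even
a single cusp changes their limit law.

For random regular graphs, edge universality is due to Huang, McKenzie and
Yau \cite{HMY}. Gaussian behavior of eigenvectors was studied in
\cite{BS,HHY}. Our twists play the part of the local resampling in
\cite{BHY,HMY}, and we follow their scheme of a local law followed by loop
equations. Averaging over twists along a random geodesic goes back to
Thurston's description of the Weil--Petersson metric \cite{Wol86}.
We identify the limit by the uniqueness theorem of Bourgade and Huang
\cite{BH}.

The function $M_1$ is, up to sign, the Airy--Green function of critically
spiked random matrices \cite{BV,BGS}. The constant $1/3$ is the mass that a
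free stable law of index $3/2$ gives to a half-line; compare \cite{HK}.

\subsection{The Green function of a closed surface}

We view a cusped surface as a closed surface with $n$ punctures. Let $Y$ be
closed of genus $g$, with area $\A=4\pi(g-1)$, eigenvalues
$0=\lambda_0<\lambda_1\le\cdots$, and resolvent $G(z)=(\Delta-z)^{-1}$.
Put $\alpha_j=L^2(1/4-\lambda_j)$. Write $z=1/4-\nu^2$ with
$\operatorname{Re}\nu\ge0$. The Green function and the spherical function of
the hyperbolic plane $\HH$ are
\[
 H_\nu(d)=\tfrac1{2\pi}Q_{\nu-1/2}(\cosh d),\qquad
 \varphi_\nu(d)=P_{\nu-1/2}(\cosh d).
\]
They satisfy
\begin{equation}\label{i:kappa}
 H_{-\nu}-H_\nu=\kappa\varphi_\nu,\quad \kappa=\tfrac12\tan\pi\nu,\qquad
 H_\nu-H_0=-\tfrac\pi4\nu\varphi_0+O(|\nu|^2).
\end{equation}

\begin{theorem}[Green function at the edge]\label{thm:green}
Let $Y$ have law $\PP_{g,0}$ and let $y_1,\ldots,y_n$ be independent uniform
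points of $Y$. With $z=1/4-\zeta L^{-2}$, put
\[
 M^g(\zeta)_{ab}=-\A L^{-2}\bigl(G(z)-\delta_{ab}H_0\bigr)(y_a,y_b).
\]
Then $((\alpha_j)_{j\ge1},M^g)$ converges in law to $((\ai_j)_{j\ge1},M_n)$.
The convergence of $M^g$ is locally uniform away from the limiting poles.
\end{theorem}

\subsection{Proof structure and conventions}

The proof has three steps.

First, we describe the effect on $G$ of a twist along a closed geodesic of
length a large multiple of $\log g$ (Sections~\ref{sec:geo}
and~\ref{sec:twist}). Such geodesics are equidistributed, and the twist
preserves Weil--Petersson measure. It sends the waves arriving at a point
from the two sides of the geodesic to two independent locations. This gives
a uniform bound for $G$ near $1/4$ (Section~\ref{sec:uniform}).

Second, repeated twists split the Green function at a point into independent
pieces. This gives Gaussian eigenfunctions and a covariance formula. An
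infinitesimal twist then gives the loop equations and
Theorem~\ref{thm:green} (Section~\ref{sec:edge}).

Third, we show that the punctures are asymptotically uniform, and that each
acts near $1/4$ as a perturbation of rank one. The coupling is exactly
critical (Section~\ref{sec:cusps}).

\begin{center}\small
\begin{tabular}{@{}ll@{}}
\toprule
Length & Role\\
\midrule
$r=10^{-4}\log g$ & range of the local model for $G$\\
$\ell_0=B_0\log g$ & mixing time of the geodesic flow\\
$\ell=B\log g$ & length of the twisting geodesics\\
\bottomrule
\end{tabular}
\end{center}

We write $U\lesssim V$ for $U\le(\log g)^CV$. The genus is always large.
Pairings $\langle\cdot,\cdot\rangle$ are bilinear. A \emph{solution} is a
function annihilated by $\Delta-z$. We use interior elliptic estimates for
solutions without comment.

\section{Regular surfaces and long closed geodesics}\label{sec:geo}

Until Section~\ref{sec:cusps}, all surfaces are closed and $\PP=\PP_{g,0}$.
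A \emph{frame} is a unit tangent vector $x$ of $Y$. It determines a covering
$w\mapsto xw$ of $Y$ by $\HH$, whose base point we call $o$. The group
$\mathrm{PSL}_2(\R)$ acts on frames on the right, and $\mathsf g_t$ denotes
the geodesic flow. We write $\PP_x,\E_x$ for averages over a uniform frame.

\subsection{Regular surfaces}

Let $\mathsf n(t)$ be the mean number of lifts of $xo$, other than $o$, in
the ball $B(o,t)$. Put $\mathsf q=\sup_{t\le2\ell}e^{-t}\mathsf n(t)$.
Let $\mathcal S$ be the set of surfaces with systole at least $1/\log g$.
A surface in $\mathcal S$ is \emph{mixing} if $\lambda_1\ge1/400$. It is
\emph{regular} if $\lambda_1\ge1/200$, if $\mathsf q\le g^{-1/20}$, and if the
deck transformations moving any given point by at most $10r$ generate a
cyclic group. On a regular surface, a ball of radius $5r$ in $\HH$ contains
$\lesssim1$ lifts of any point.

\begin{lemma}\label{lem:regular}
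We have $\PP(\mathcal S)\to1$ and $\E[\mathsf q\one_{\mathcal S}]=O(g^{-0.99})$.
The surfaces in $\mathcal S$ that are not regular have probability
$O(g^{-0.9})$.
\end{lemma}
\begin{proof}
The systole is below $\epsilon$ with probability $O(\epsilon^2)$ \cite{Mir13}.
The cyclic condition fails with probability $\lesssim e^{21r}/g$ \cite{MT}.
We use two results of \cite[\S1]{LW}. The first is
$\PP\{\lambda_1<1/4-b^2\}\le g^{1-4b+o(1)}$, which we apply with $b=0.49$.
The second says that, after removing a set of probability
$O(g^{\epsilon-1})$, the expected number of primitive closed geodesics of
length at most $t\le2\ell$ is $O(e^t)$. On the removed set the deterministic
bound $O(ge^t)$ applies \cite[Lemma~6.6.4]{Buser}. The full expectation is
therefore $O(g^\epsilon e^t)$.

A conjugacy class of length $l\le t$ contributes at most
$2l\sinh(t/2)/(\A\sinh(l/2))$ to $\mathsf n(t)$. Summing over classes and over
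integers $t$ gives $\E[\mathsf q\one_{\mathcal S}]\lesssim g^{\epsilon-1}$.
Markov's inequality finishes the proof.
\end{proof}

Let $d(w,w')\le\ell$ and $u\le5r$. Rotating the frame about $w$ shows that
\begin{equation}\label{g:approach}
 \PP_x\{B(w',u)\text{ contains a lift of }xw\text{ other than }w\}
 \le Ce^{2u}\mathsf q.
\end{equation}
Define
\[
 R_x(w,w')=G(xw,xw')-H_\nu(w,w'),\qquad \bar R=\E_xR_x(o,o),
\]
and
\[
 \Lambda(z)=\sup_{x,y}\Bigl|G(xo,y)-\sum_{xw=y,\ d(o,w)\le r}H_\nu(o,w)\Bigr|.
\]
Suppose that $Y$ is regular and $\Lambda\le1$. Since a logarithmic
singularity is square integrable along circles, the frames in
\eqref{g:approach} contribute $\lesssim e^{2u}\mathsf q$ to $\E_x|R_x(w,w')|^2$.
We discard such frames whenever we need $R_x$ to be smooth.

\begin{lemma}\label{lem:basic}
Let $Y$ be regular.
\begin{enumerate}
\item[(a)] If $|\nu|\le1/4$ and $d(w,w')\le\ell$, then
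$|\E_xR_x(w,w')-\bar R\varphi_\nu(w,w')|\lesssim\mathsf q$.
\item[(b)] If $z$ is fixed, and stays a fixed distance from the spectrum of
$Y$ and from $[1/4,\infty)$, then $\Lambda(z)\le g^{-c}$ for some $c>0$.
\item[(c)] If $\Lambda(z)\le1$ and $|\Ima z|\ge cg^{-2/3}$, then for every $y$,
\begin{equation}\label{g:ward}
 \frac1\A\int_Y|G(y,y')|^2dy'=\frac{\Ima G(y,y)}{\A\Ima z}\lesssim g^{-1/3}.
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
The mean in (a) is radial, and $\Delta-z$ maps it to the radial measure
$d\mathsf n$. At distance $d$ it therefore equals
\[
 \bar R\varphi_\nu(d)+\int_0^d
 \bigl(H_\nu(d)\varphi_\nu(t)-\varphi_\nu(d)H_\nu(t)\bigr)\,d\mathsf n(t).
\]
Now use $|H_\nu(t)|\lesssim e^{-(1/2+\operatorname{Re}\nu)t}$ and
$|\varphi_\nu(t)|\lesssim e^{-(1/2-\operatorname{Re}\nu)t}$.

For (b), each ball of radius $5r$ in $Y$ is isometric to a ball in $\HH$ or
in a hyperbolic annulus. By the Combes--Thomas estimate, the Green functions
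of $Y$ and of this model decay at a fixed exponential rate. They consequently
differ by $\lesssim e^{-cr}$ within distance $r$ of the centre. The model Green function
is the periodization of $H_\nu$. Part (c) is the resolvent identity.
\end{proof}

\subsection{Closing a random geodesic}

On a mixing surface, mean-zero functions on the frame bundle satisfy
\begin{equation}\label{g:decay}
 |\E_xf(xh)f'(x)|\le Ce^{-c\,d(o,ho)}\|f\|_{H^3}\|f'\|_{H^3},
\end{equation}
with absolute constants \cite{Ratner,Matheus}.

\begin{lemma}\label{lem:closing}
There are constants $B_0\ge100$ and $B\ge1000B_0$ for which the following
hold on every mixing surface, with $\varepsilon=e^{-100\ell_0}$.
\begin{enumerate}
\item[(a)] Let $x$ be uniform and $t\ge\ell_0$. After moving $x\mathsf g_t$ and
the past $(x\mathsf g_u)_{u\le0}$ by $O(g^{-10})$, the former is uniform and
independent of the latter, up to a density factor $1+O(g^{-10})$.
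If $t\ge\ell/10$, then $g^{-10}$ may be replaced by $\varepsilon$.
\item[(b)] There is a function $\phi\ge0$, independent of $Y$ and supported
on $\ell+O(\varepsilon)$, with the following property. Let
$\mu_Y=\sum_\gamma\phi(\operatorname{length}\gamma)\,dt$ be the resulting
measure on oriented closed geodesics with a marked origin. It can be coupled
with a measure of density $1+O(\varepsilon)$ relative to $\PP_x$, so that
$d(\dot\gamma(t),x\mathsf g_t)=O(\varepsilon)$ for $0\le t\le0.9\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b,b'$ be independent group elements whose density is a smooth bump of
radius $\epsilon$ about the identity. By \eqref{g:decay}, the transition
density of $x\mapsto xb\mathsf g_tb'$ is $1+O(\epsilon)$ once
$t\ge C\log(g/\epsilon)$. Taking $\epsilon=g^{-10}$ fixes $B_0$, and taking
$\epsilon=\varepsilon$ then fixes $B$.

For (a), write $b=b_1b_2$ with $b_1$ unstable and $b_2$ weakly stable. The
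past of $xb_1$ is within $O(\epsilon)$ of that of $x$, and
$xb_1\mathsf g_t$ is within $O(\epsilon)$ of $xb\mathsf g_tb'$.
Since $xb_1$ is uniform, this proves (a).

For (b), let $p$ be the Haar density of $b\mathsf g_{\ell/10}b'$. Give the
pair $(x,\gamma)$, with $\gamma$ in the deck group, the weight
$p(\mathsf g_{-0.9\ell}x^{-1}\gamma x)\,dx$. Its marginal in $x$ has density
$1+O(\varepsilon)$. Each pair is a closed orbit with two jumps of size
$\varepsilon$, so it is shadowed within $O(\varepsilon)$ by the axis of
$\gamma$. Project $x$ to that axis and unfold each conjugacy class. The image
measure is invariant along the axis, and its density depends only on the
length of $\gamma$.
\end{proof}

The measure $\mu_Y$ is invariant under shifts of the origin. Hence any arc
of length $0.9\ell$ on $\gamma$ may be treated as a uniform geodesic segment.

A system $\gamma_1,\ldots,\gamma_m$ is \emph{admissible} if its collars of
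half-width $(\log\log g)^2$ are embedded and disjoint. Let $Y_\tau$ be the
surface obtained by twisting a distance $\tau$ along each $\gamma_i$, the
origin being carried by the left side. Twists preserve Weil--Petersson volume
\cite{Wol83}, the lengths of the $\gamma_i$, and admissibility. Therefore
\begin{equation}\label{g:invariance}
 dY\,\mu_Y(d\gamma_1)\cdots\mu_Y(d\gamma_m)
 \text{ is twist invariant on admissible systems.}
\end{equation}
This remains true if uniform frames or points outside the collars are added.
Admissible twists do not change the closed geodesics of length below one, so
they preserve $\mathcal S$.

Let $D\subset B(o,20\ell_0)$ be a connected union of at most $g^{1/1000}$ unit
balls containing $o$. Using the frame $\dot\gamma(0)$, place $D$ in the
annular cover associated with $\gamma$. We call $\gamma$ \emph{clear} for $D$
if the $2r$-neighborhood of the union of $D$ and the core geodesic projects
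injectively to $Y$. By \eqref{g:approach},
\begin{equation}\label{g:clear}
 \mu_Y\{\gamma\text{ is not clear}\}\le g^{1/100}\mathsf q.
\end{equation}

\section{The Green function under a twist}\label{sec:twist}

We split a source into the parts that radiate to the two sides of a geodesic.
A twist translates one part and leaves the other in place, up to an explicit
correction.

\subsection{Sources and half-planes}

A \emph{source} is a smooth integrable function. For $|\nu|\le1/4$, let $e_w$
be a radial bump of radius $1/4$ about $w$, normalized so that
$\langle e_w,u\rangle=u(w)$ for solutions $u$. Fix a smooth function $\chi$
equal to $0$ on $(-\infty,-1/2]$ and to $1$ on $[1/2,\infty)$.

For an arc $I\subset\partial\HH$, let $P_I$ be the half-plane facing $I$.
Let $\chi_I$ be $\chi$ of the signed distance to $\partial P_I$, taken positive
inside $P_I$. Define
\[
 \sigma_I=(\Delta-z)(\chi_IH_\nu\sigma)
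         =\chi_I\sigma+[\Delta,\chi_I]H_\nu\sigma .
\]
The last term is supported in the strip of width one about $\partial P_I$.
Let $\omega_w$ be visual measure from $w$. Since $H_\nu(d)=O(e^{-d/2})$ for
$d\ge1$,
\begin{equation}\label{t:norm}
 \|\sigma_I\|_1\le C\|\sigma\|_1,\qquad
 \|e_{w,I}\|_1\le C\omega_w(I)^{1/2}.
\end{equation}
The derivatives of $e_{w,I}$ obey the same bound.

Suppose that $k$ arcs partition $\partial\HH$. Then $1-\sum\chi_I$ is supported
near an ideal $k$-gon, in a set that meets each unit shell about $w$ in area
$O(k)$. Green's formula gives, for a solution $u$ on $B(w,\rho+1)$ and sources
cut off at radius $\rho$,
\begin{equation}\label{t:partition}
 u(w)=\sum_I\langle e_{w,I},u\rangle+O(ke^{-\rho/2}\sup|u|).
\end{equation}
Only the values of $u$ near $w$ and near the polygon enter. In the same sense,
the sources of consecutive arcs add up to the source of their union. Unless
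we say otherwise, we cut $e_{w,I}$ off at distance $10\ell_0$ from $w$ and
ignore the resulting errors, which are $O(g^{-10})$.

Let $\mathsf P_w=d\omega_w/d\omega_o$. Comparing the behavior at infinity of
the two sides of $H_\nu e_{w,I}=\chi_IH_\nu e_w$ gives
$\langle e_{w,I},\mathsf P_\cdot(b)^{1/2+\nu}\rangle
=\one_I(b)\mathsf P_w(b)^{1/2+\nu}$. We also have the classical formulas
\[
 \varphi_\nu(w,w')=\int\mathsf P_w^{1/2+\nu}\mathsf P_{w'}^{1/2-\nu}d\omega_o,
 \qquad
 \mathsf P_w(b)^{1/2-\nu}
 =c_\nu\int\frac{\mathsf P_w(b')^{1/2+\nu}}{|b-b'|^{1-2\nu}}\,d\omega_o(b'),
\]
the second for $\operatorname{Re}\nu>0$, with $c_\nu\sim2\pi\nu$ as $\nu\to0$.
At $\nu=0$ it follows that, for any partition,
\begin{equation}\label{t:add}
 \sum_I\varphi_0(e_{w,I},e_{w',I})=\varphi_0(w,w').
\end{equation}
For a half-circle $I$ and small $\nu$ with positive real part, it follows that
\begin{equation}\label{t:cross}
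 |\varphi_\nu(e_o-e_{o,I},e_{o,I})|
 =\Bigl|c_\nu\int_{I^c}\int_I|b-b'|^{2\nu-1}d\omega_o\,d\omega_o\Bigr|
 \asymp|\nu|.
\end{equation}

\subsection{The twist identities}

Take an admissible system of boundedly many geodesics. Let $\mathsf A$ be the
disjoint union of their annular covers, with projection $\pi$ and Fermi
coordinates $(\rho,t)$. Let $C=\bigcup C_i$ be the union of the collars
$|\rho|<2$. On $\mathsf A$ put
\[
 R=G(\pi\cdot,\pi\cdot)-G_{\mathsf A},\qquad
 \sigma^+=(\Delta-z)(\chi G_{\mathsf A}\sigma),\qquad
 \sigma^-=\sigma-\sigma^+,\qquad
 \sigma^\tau=\sigma^-+\mathsf t_\tau\sigma^+,
\]
where $\mathsf t_\tau$ is translation along the core. Within distance
$\ell/10$ of the origin, these objects agree with their counterparts on $\HH$
up to $O(g^{-10})$. On $\mathsf A$, the symbol $\varphi_\nu$ denotes the
periodized spherical function.

We realize $Y_\tau$ on the manifold $Y$ by pulling back the metric of $C$
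under $\Theta(\rho,t)=(\rho,t+\tau\chi(\rho))$. The area form is unchanged, and
$\Delta_\tau=\Delta+W$ with $W$ supported in the strips $|\rho|\le1/2$.
The twisted annulus is isometric to $\mathsf A$ by $\Theta$. We write $R_\tau$
for the kernel $R$ of $Y_\tau$, in its own Fermi coordinates. Put
\[
 T=W(1+G_{\mathsf A}W)^{-1}=W-WG_{\mathsf A,\tau}W,\qquad \T=T(1+RT)^{-1}.
\]
For $|\tau|\le2\ell$, the operator $T:H^1(C)\to H^{-1}(C)$ has norm
$\lesssim1$, because $e^{-d/2}$ is integrable along the core.

\begin{lemma}\label{lem:twist}
Let $y,y'\in Y$ lie outside the strips, and put $G_y=G(y,\cdot)$. Let each
source be supported in a connected subset of $\mathsf A$ that contains one of
the $C_i$ and meets $\pi^{-1}(\pi C)$ only there. If $1+RT$ is invertible, then
\begin{align}
 G_\tau(y,y')&=G(y,y')-\langle G_y,\T G_{y'}\rangle,\label{t:a}\\
 G_\tau(y,\sigma^\tau)&=G(y,\sigma)-\langle G_y,\T R\sigma\rangle,\qquad
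 \T R\sigma=W\bigl((R_\tau\sigma^\tau)\circ\Theta\bigr),\label{t:b}\\
 R_\tau(\sigma_1^\tau,\sigma_2^\tau)
 &=R(\sigma_1,\sigma_2)-\langle R\sigma_1,\T R\sigma_2\rangle.\label{t:c}
\end{align}
Identity \eqref{t:c} also holds with both $R$ and $R_\tau$ replaced by
$\kappa\varphi_\nu$.
\end{lemma}
\begin{proof}
On $C$ we have $1+GW=(1+RT)(1+G_{\mathsf A}W)$. Hence $\T=W(1+GW)^{-1}$, which
gives \eqref{t:a}, $G_\tau W=G\T$ and $W(1-G\T)=\T$.

Put $v=G_{\mathsf A}\sigma$ and $\sigma'=\sigma+Wv$, so that
$G_{\mathsf A,\tau}\sigma'=v$. Since
$(\Delta_\tau-z)G\sigma=\sigma'+WR\sigma$, we obtain
\[
 G_\tau\sigma'=G\sigma-G\T R\sigma,\qquad
 G_\tau\sigma'-v=(1-G\T)R\sigma .
\]
Applying $W$ to the second identity gives $\T R\sigma$. Pairing it, for
$\sigma=\sigma_2$, with $\sigma_1+Wv_1$ gives the right side of \eqref{t:c}.
Finally, $v\circ\Theta^{-1}$ and $(1-\chi)v+\mathsf t_\tau(\chi v)$ differ by a
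function supported in the strips. Thus $\sigma'\circ\Theta^{-1}$ and
$\sigma^\tau$ pair equally with every function that is a solution on $C$.
This proves \eqref{t:b} and \eqref{t:c}.

The computation used only the resolvent identity. By analytic continuation,
that identity holds for the Green function of $\mathsf A$ at $-\nu$. By
\eqref{i:kappa}, this function is $G_{\mathsf A}+\kappa\varphi_\nu$, both
before and after the twist.
\end{proof}

From now on, $\delta>0$ is a small constant, chosen at the end of
Section~\ref{sec:uniform}.

\begin{lemma}\label{lem:stable}
Let $Y$ be regular, $|\Ima z|\ge cg^{-2/3}$ and $\Lambda(z)\le Cg^{-\delta}$.
For an admissible system and $|\tau|\le2\ell$, we have $\|\T\|\lesssim1$ and
$\sup_{C\times C}|R_\tau|\lesssim\sup_{C\times C}|R|$. The surface $Y_\tau$ is
mixing and satisfies \eqref{g:ward}.
\end{lemma}
\begin{proof}
By admissibility, $R$ is smaller on $C\times C$ than every power of
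$1/\log g$. This and \eqref{t:c} give the first two bounds. They also give
$|\Ima G_\tau(y,y)|\lesssim1$ for $y$ in the collars, while \eqref{t:a} gives
it elsewhere. This proves \eqref{g:ward}.

By Lemma~\ref{lem:basic}(b), $1+RT$ is also invertible at $z=1/400$
throughout the twist. So no eigenvalue crosses this value.
\end{proof}

\section{A uniform bound for the Green function}\label{sec:uniform}

\begin{proposition}\label{prop:uniform}
There is $\delta>0$ such that the regular surfaces with
$\Lambda(1/4+ig^{-2/3})>g^{-\delta}$ have probability $O(g^{-2})$.
\end{proposition}

Let $z=1/4+i\eta$ with $g^{-2/3}\le\eta\le\eta_0$, where $\eta_0$ is a small
absolute constant. Let $\Omega_z$ be the set of regular surfaces with
$\Lambda(z)\le g^{-\delta}$. We improve this bound first at typical frames and
then everywhere. In this section, the exponents $c>0$ do not depend on
$\delta$, provided $\delta$ is small.

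\subsection{Typical frames}

\begin{lemma}\label{lem:typical}
Outside an event of probability $g^{-10}$, every $Y\in\Omega_z$ satisfies
\begin{equation}\label{u:typical}
 \E_x|R_x(w,w')|^2\le g^{-2c}\qquad\text{whenever }d(w,w')\le\ell.
\end{equation}
\end{lemma}
\begin{proof}
For $d(w,w')\ge\ell_0$, this follows from Lemma~\ref{lem:closing}(a) and
\eqref{g:ward}. Put
\[
 \mathsf F=\sup_{d(w,w')\le\ell}\|R_x(w,w')-\bar R\varphi_\nu(w,w')\|_{L^2(\PP_x)}.
\]
We know that $|\bar R|\le2g^{-\delta}$, and we must show that
$\mathsf F+|\bar R|\le g^{-c}$.

\emph{Transmission across a geodesic.}
Fix $w,w'\in B(o,2\ell_0)$, and join them to $o$ by a set $D$ made of
$\lesssim1$ unit balls. For $\gamma$ clear and $\tau=\ell/2$, put
\begin{equation}\label{u:Z}
 Z(\gamma)=R_\tau(e_w^-,\mathsf t_\tau e_{w'}^+)
 =R(e_w^-,e_{w'}^+)-\langle Re_w^-,\T Re_{w'}^+\rangle .
\end{equation}
We claim that, outside an event of probability $g^{-100}$,
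\begin{equation}\label{u:Zsmall}
 \mu_Y\{\gamma\text{ clear}:|Z(\gamma)|>g^{-1/100}\}\le g^{-1/100}.
\end{equation}

Call two geodesics separated if their sets $\pi(C\cup D)$ are at distance more
than $r$, and $|G|\le g^{-1/20}$ between these sets. By \eqref{g:ward}, the
pairs that are not separated have measure at most $g^{-1/5}$. Suppose that
\eqref{u:Zsmall} fails. Then the pairwise separated $m$-tuples of clear
geodesics with $|Z|>g^{-1/100}$ have measure at least $g^{-m/100}/2$.
Twist along all $m$ geodesics at once. By \eqref{t:c}, each of the $m$
quantities $|R_\tau(e_w^-,\mathsf t_\tau e_{w'}^+)|$ is still at least
$g^{-1/100}/2$.

The twisted surface is mixing and satisfies \eqref{g:ward}. On such a surface,
$\dot\gamma(0)$ and $\dot\gamma(\ell/2)$ are independent uniform frames, up to
$O(\varepsilon)$. By Chebyshev's inequality, the tuples just described have
measure at most $g^{-m/4}$ there. Now \eqref{g:invariance} bounds the
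probability that \eqref{u:Zsmall} fails by $2g^{m/100-m/4}$. A large $m$ proves
the claim. Below we use it for $O(g^{12})$ configurations, obtained from a
$g^{-10}$-net of distances $d(w,w')$.

For clear $\gamma$ we have $|R|\le2g^{-\delta}$ on $C\cup D$. The last term of
\eqref{u:Z} is then a Lipschitz function of $R$ with constant
$\lesssim g^{-\delta}$. Let $\mathsf k$ be its value at $\bar R\varphi_\nu$.
By \eqref{u:Zsmall} and \eqref{g:clear},
\begin{equation}\label{u:oneside}
 \|R_x(e_w^-,e_{w'}^+)-\mathsf k\|_{L^2(\PP_x)}
 \lesssim g^{-\delta}\mathsf F+g^{-c}.
\end{equation}

\emph{Fluctuations.}
Put $K=\lceil g^{\delta/2}\rceil$ and let $d=d(w,w')\le\ell_0$.
By \eqref{t:partition}, outside a set of frames of probability $g^{-c}$,
\[
 R_x(w,w')=\sum_IR_x(e_w-e_{w,I},e_{w',I})+\sum_IR_x(e_{w,I},e_{w',I}).
\]
For at most $K$ arcs, \eqref{u:oneside} shows that the first sum has standard
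deviation $\lesssim g^{-\delta/2}\mathsf F+Kg^{-c}$. We show that the second
has standard deviation $o(\mathsf F)$.

Fix a small absolute $\epsilon$. If $d\ge\epsilon\log K$, use the two arcs cut
out by the bisector of $[w,w']$. Then \eqref{t:norm} gives the bound
$Ce^{-d/4}\mathsf F$. Otherwise use $K$ arcs of equal size as seen from $w$.
Let $w_I$ be the point of $\partial P_I$ nearest to $w$. Cutting the sources
off at distance $10\epsilon\log K$ from $w_I$ costs $O(K^{-\epsilon}\mathsf F)$.
In a frame based at $w_I$, each centred term then has $H^3$ norm at most
$K^{C\epsilon-1}\mathsf F$. All but a fraction $O(K^{-1/2})$ of the pairs
satisfy $d(w_I,w_J)\ge\log K$. By \eqref{g:decay}, the variance of the sum is
at most $K^{C\epsilon-c}\mathsf F^2$.

Together with Lemma~\ref{lem:basic}(a), this gives
$\mathsf F\le o(\mathsf F)+g^{-c}$. Hence $\mathsf F\le2g^{-c}$.

\emph{The mean.}
Take $w=w'=o$ in \eqref{u:oneside} and average. We obtain
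$|\bar Rf(\bar R)|\le g^{-c}$, where
\[
 f(u)=\varphi_\nu(e_o^-,e_o^+)
 -u\langle\varphi_\nu e_o^-,T(1+u\varphi_\nu T)^{-1}\varphi_\nu e_o^+\rangle .
\]
For $|u|\le g^{-\delta/3}$ we have $|f'|+|f''|\lesssim1$. By \eqref{t:cross},
$|f(0)|\asymp|\nu|$. If $|\nu|\ge g^{-\delta/2}$, it follows that
$|\bar R|\le g^{\delta-c}$.

If $|\nu|<g^{-\delta/2}$, the last assertion of Lemma~\ref{lem:twist} gives
$f(\kappa)=\varphi_\nu(e_o^-,\mathsf t_{\ell/2}e_o^+)=O(g^{-10})$.
So $f'$ is nearly constant and of order one. Hence $\bar R$ is within
$Cg^{-c/2}$ of $0$ or of $\kappa$. Finally $\Ima G(y,y)\ge0$, which gives
$\Ima(\bar R-\pi\nu/4)\ge-C|\nu|^2$ by \eqref{i:kappa}. Since
$\arg\nu=-\pi/4$, the second alternative forces $|\nu|\le Cg^{-c/2}$.
In both cases $|\bar R|\le Cg^{-c/2}$.
\end{proof}

\subsection{All pairs of points}

\begin{lemma}\label{lem:all}
The surfaces in $\Omega_z$ that satisfy \eqref{u:typical} and
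$\Lambda(z)>g^{-\delta}/2$ have probability at most $g^{-10}$.
\end{lemma}
\begin{proof}
We may assume $c\le10^{-5}$ in \eqref{u:typical}. Given a frame $x$ and a point
$y$, put
\[
 u=G(x\,\cdot,y)-\sum_{xw=y,\ d(o,w)\le r}H_\nu(\cdot,w).
\]
This is a solution bounded by $2g^{-\delta}$ on $B(o,r/2)$. If
$\Lambda>g^{-\delta}/2$, gradient estimates give $|u(o)|>g^{-\delta}/4$ for a
set of pairs $(x,y)$ of probability at least $g^{-3}$. It therefore suffices
to bound the probability of such triples $(Y,x,y)$ by $g^{-13}$.

\emph{Finding many large contributions.}
Put $K=\lceil g^\delta\rceil$. Divide $\partial\HH$ into $2K$ equal cells, and
choose a uniform point in every second cell. These points bound arcs
$I_1,\ldots,I_K$. Let $b_k$ be the midpoint of the cell contained in $I_k$.

Let $\mathcal B$ be the set of deck transformations moving $o$ by at most
$4r$. It has $\lesssim1$ elements, all powers of a single one. Exclude the index
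$k$ if $b_k$ is within $K^{-1/10}$ of a fixed point of that element, or of the
direction of a lift of $xo$ or $y$ in $B(o,4r)\setminus\{o\}$. Near each
remaining $b_k$, every $\beta\in\mathcal B$ has derivative $O(K^{1/5})$.
Moreover $|\beta b_k-b_k|\gtrsim K^{-1/5}$ for $\beta\ne1$.

Two remaining indices \emph{conflict} if some $\beta\in\mathcal B$ maps one of
$b_k,b_{k'}$ to within $K^{-1/2}$ of the other. The indices conflicting with
$k$ lie in $\lesssim1$ arcs of length $O(K^{-3/10})$. Call a remaining index
\emph{large} if $|G(xe_{o,I_k},y)|>g^{-c/4}$. For a remaining index, the
subtracted lifts of $y$ lie outside the support of $\chi_{I_k}$. Hence
$G(xe_{o,I_k},y)$ differs by $O(g^{-c})$ from the $k$th term of
\eqref{t:partition}, taken with $\rho=r/2-1$.

Fix $m\ge200/c$, and assume $\delta<c/(100m)$. Suppose that there are no $m$
pairwise nonconflicting large indices. Then the large and the excluded arcs
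are covered by $\lesssim1$ blocks of consecutive arcs, each of length
$\lesssim K^{-1/10}$. Treat each block as a single arc. By \eqref{t:norm} and
\eqref{t:partition},
\[
 |u(o)|\lesssim K^{-1/20}g^{-\delta}+Kg^{-c/4}.
\]
Consequently, if $|u(o)|>g^{-\delta}/4$, there is a nonconflicting $m$-tuple
of indices that are all large with probability at least $K^{-m}$ over the
choice of endpoints. Relabel these indices $1,\ldots,m$.

\emph{Closing the boundary geodesics.}
On $\partial P_{I_i}$, choose a tangent frame uniformly within distance one of
the point nearest to $o$. These frames are independent, and each has bounded
density on a set of bounded diameter. Use Lemma~\ref{lem:closing}(b) to couple
them with closed geodesics $\gamma_i$. We claim that, with probability
$1-g^{-c}$, the system is admissible, and its collars avoid $y$ and the
segments from $o$ to the origins $\gamma_i(0)$, except at their endpoints.

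First consider encounters at times $|t|,|t'|\le r$. They come from elements of
$\mathcal B$, or from lifts of $y$ in $B(o,4r)$. Such lifts are far from
$P_{I_i}$. The arc $\beta I_i$ has length $O(K^{-4/5})$ and lies at distance at
least $K^{-1/2}/2$ from $I_j$, unless $i=j$ and $\beta=1$. So $\beta P_{I_i}$
is at distance at least $\frac14\log K$ from $P_{I_j}$ and from its segment.
There are therefore no such encounters.

For the other encounters, take times on a unit grid. By symmetry, let $t>r$
be the later of the two times. The times $0,t,t'$ always lie on an arc of
length $0.9\ell$, so we may treat the geodesics as uniform segments.
Suppose that the other point is not of the form $\gamma_i(t')$ with
$t'>t-r/2$. Condition on it, and on the path up to time $t-r/2$ at unit
precision. Then $\gamma_i(t)$ has bounded density on a circle of radius $r/2$.
It comes near one of the $\lesssim1$ relevant lifts with probability
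$e^{-r/2+o(r)}$. If instead $t-r/2<t'\le t$, an encounter places $\gamma_i(t)$
within $r/4+o(r)$ of the axis of the cyclic group at $\gamma_i(t-r)$.
Conditionally on the path up to time $t-r$, this has probability at most
$e^{-3r/8+o(r)}$. A union bound proves the claim.

\emph{Twisting.}
Twist by $\tau=\ell/2$ along all the $\gamma_i$. Let $\sigma_i$ be the translate
of $e_{o,I_i}$ by $\tau$. By \eqref{t:b}, for each large $i$ one of
\[
 Z_{i0}=|G_\tau(y,\sigma_i)|,\qquad
 Z_{ij}=\|R_\tau\sigma_i\|_{L^1(C_j)}\quad(1\le j\le m)
\]
is $\gtrsim g^{-c/4}$. By \eqref{g:invariance}, we may fix $(Y_\tau,x,y)$ and
sample the $\gamma_i$ independently from $\mu_{Y_\tau}$, conditioned on their
origins lying in the prescribed bounded sets. This costs a factor $\lesssim1$.

The source $\sigma_i$ is bounded by $Ce^{-|t-\ell/2|/2}$ along $\gamma_i$.
By Lemma~\ref{lem:closing}(a) and \eqref{g:ward}, for $j\ne i$ the mean of
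$Z_{ij}$ over $\gamma_i$ is $\lesssim g^{-1/6}$. The same bound holds for the
part of $Z_{ii}$ coming from times at least $\ell_0$ apart. The rest of $Z_{ii}$
involves pairs of points attached to one uniform frame of $Y_\tau$. Outside a
set of frames of probability $\lesssim1/g$, \eqref{t:a} and \eqref{g:ward} show
that the twist changes $R_x(w,w')$ by $\lesssim g^{-1/3}$ in mean. Since
$|R_\tau|\le1$ on $C\times C$, \eqref{u:typical} bounds this part by
$\lesssim g^{-c}$. Thus each event $Z_{ij}\gtrsim g^{-c/4}$ has probability at
most $g^{-c/2}$ over $\gamma_i$, given the other geodesics.

Choose a witness $j(i)$ for each $i$. The graph with edges $\{i,j(i)\}$, for
$j(i)\notin\{0,i\}$, is three-colorable. So it has an independent set of size
at least $m/3$. Conditionally on the other geodesics, the events indexed by
this set are independent. Summing over witnesses and tuples, the probability
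that $|u(o)|>g^{-\delta}/4$ is $\lesssim K^{2m}g^{-cm/6}$. This is below
$g^{-13}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Choose $\delta$ small enough for both lemmas. By Lemma~\ref{lem:basic}(b), we
may also arrange that $\Lambda(1/4+i\eta_0)\le g^{-\delta}/2$ on regular
surfaces. The function $\Lambda$ is $g^2$-Lipschitz in $\eta\ge g^{-2/3}$.
Decrease $\eta$ in steps of $g^{-3}$, applying the two lemmas at each step.
\end{proof}

\section{The spectral edge of a closed surface}\label{sec:edge}

Let $\Omega$ be the set of regular surfaces with
$\Lambda(1/4+ig^{-2/3})\le g^{-\delta}$. Then
$\PP(\mathcal S\setminus\Omega)=O(g^{-0.9})$. We write $\E'$ for expectation
restricted to $\Omega$, including the average over frames.

From now on $z=1/4-\zeta L^{-2}$, with $\zeta$ in a fixed compact subset of
$\mathbb C\setminus\R$ that is closed under conjugation. For two such
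parameters, the spectral expansion and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:CS}
 |G(y,y';z)-G(y,y';z')|\le C\,|\Ima G(y,y;z')\,\Ima G(y',y';z')|^{1/2}.
\end{equation}
Hence $\Lambda(z)\le Cg^{-\delta}$ on $\Omega$.

A hat denotes multiplication by $-\A L^{-2}$. Take real eigenfunctions
$\psi_j$ of mean square one. Then
$\hat G(y,y')=\sum_j\psi_j(y)\psi_j(y')/(\alpha_j-\zeta)$. Put
\[
 s(\zeta)=-\A L^{-2}\bigl(\bar R+(H_\nu-H_0)(0)\bigr),\qquad
 s[\zeta,\zeta']=\frac{s(\zeta)-s(\zeta')}{\zeta-\zeta'}
 =\sum_j\frac1{(\alpha_j-\zeta)(\alpha_j-\zeta')}.
\]
The function $s$ preserves the upper half-plane. Its values and derivatives on
our compact set are therefore bounded by $C|s(\zeta)|$, for any $\zeta$ in the
set. Since $L^3=\pi\A/4$, \eqref{i:kappa} gives
\begin{equation}\label{e:scale}
 -\A L^{-2}\bar R=s(\zeta)-\sqrt\zeta+O(L^{-1}),\qquad
 \hat\kappa=-2\sqrt\zeta+O(L^{-1}).
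\end{equation}
Define $\mathsf E^2=1+\sup\E'|\hat R_x(w,w')|^2$, the supremum being over
$\zeta$ and over $d(w,w')\le\ell$. We shall see that $\mathsf E=O(1)$.

For one admissible geodesic, put $\dot W=\partial_\tau W|_{\tau=0}$ and
$\mathsf D(\zeta)=\tr(\dot WR)$. Then
\begin{equation}\label{e:ds}
 \partial_\tau s=-\partial_\zeta\mathsf D.
\end{equation}
Indeed, $\partial_\tau\tr G^2=-2\tr(\dot WG^3)=-\partial_z^2\tr(\dot WR)$,
because the annulus term vanishes under the reflection $t\mapsto-t$.
Now integrate in $z$ from $-\infty$.

Throughout, $F$ is a smooth function of finitely many values $s(\zeta_k)$,
bounded together with its first two derivatives. Complex conjugates are
treated as values at $\bar\zeta_k$. We write $F_k$ for the partial derivatives.

\subsection{Splitting a frame into independent frames}

Put $K=\lceil g^{\delta/100}\rceil$.

\begin{lemma}\label{lem:split}
Let $w_1,\ldots,w_4\in B(o,2\ell_0)$ and $e_a=e_{w_a}$. Partition $\partial\HH$
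into at most $4K$ arcs. Let $Y$ be random in $\mathcal S$, with a uniform frame
$x$. There is a coupling with a surface $Y'$ of the same law, carrying
independent uniform frames $x_I$, such that the following holds outside an
event of probability $O(g^{-0.8})$. Both surfaces lie in $\Omega$, their
functions $s$ differ by at most $g^{-\delta/2}$, and
\begin{equation}\label{e:split}
 \hat R_x(e_a,e_b)=\sum_I\hat R_{x_I}(e_{a,I},e_{b,I})
 +\sum_{I\ne J}\hat G(x_Ie_{a,I},x_Je_{b,J})+\mathcal E_{ab}.
\end{equation}
Here the sums are evaluated on $Y'$, and
$\|\mathcal E_{ab}\|_{L^2}\le g^{-\delta/2}\mathsf E$. Any fixed number of
independent frames may be split simultaneously. The Green function between two
of them is then replaced by the corresponding double sum.
\end{lemma}
\begin{proof}
We detach the arcs one at a time, ignoring sources of norm below $g^{-10}$.
Suppose that the arcs $J<I$ already have their own frames. The frame $x$ then
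carries the sources $e_a-\sum_{J<I}e_{a,J}$. Couple the geodesic
$x\,\partial P_I$ with a closed geodesic $\gamma$ of law $\mu_Y$.
By \eqref{g:clear} and Lemma~\ref{lem:regular}, with probability
$1-O(g^{-0.9})$ it is clear for a set containing these sources, and it stays at
distance more than $2r$ from the sources already detached.

Twist by $\ell/2$. The functions $\chi_I\chi_J$ are supported in the strip
about $\partial P_I$. So, by Lemma~\ref{lem:twist}, the twist moves exactly the
sources $e_{a,I}$ to the frame $\dot\gamma(\ell/2)$. Each correction term in
that lemma contains two fields on $C$. One is $\lesssim Kg^{-\delta}$
uniformly. The other, after normalization, has $L^2$ norm $\lesssim K\mathsf E$;
for detached sources we use
$\E'\sum_j|\alpha_j-\zeta|^{-2}\le C\mathsf E$. By \eqref{e:ds}, the function
$s$ changes by $\lesssim g^{-\delta}$.

The twisted surface is mixing. By \eqref{g:invariance}, its law is within
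$O(g^{-0.9})$ of the original law in total variation. By
Lemma~\ref{lem:closing}, its frames $\dot\gamma(0)$ and $\dot\gamma(\ell/2)$
are independent and uniform up to $O(\varepsilon)$. This completes one step.
After the last step, the source left at $x$ is negligible by
\eqref{t:partition}. Summing the errors proves the lemma. Additional frames
are treated in turn in the same way.
\end{proof}

\begin{lemma}[Covariance]\label{lem:cov}
Let $w_1,\ldots,w_4$ form two pairs, each of bounded diameter, at distance at
most $0.9\ell$ from each other. Put $\varphi_{ab}=\varphi_0(w_a,w_b)$. Then
\begin{multline*}
 \E'\bigl[F\,\hat R_x(w_1,w_2;\zeta)\,\hat R_x(w_3,w_4;\zeta')\bigr]
 =\E'\bigl[F\,(s(\zeta)-\sqrt\zeta)(s(\zeta')-\sqrt{\zeta'})\bigr]
   \varphi_{12}\varphi_{34}\\
 +\E'\bigl[F\,s[\zeta,\zeta']\bigr]
   (\varphi_{13}\varphi_{24}+\varphi_{14}\varphi_{23})+O(g^{-c}\mathsf E^2).
\end{multline*}
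\end{lemma}
\begin{proof}
Suppose first that the points lie in $B(o,2\ell_0)$. Choose the partition so
that $\omega_{w_a}(I)\le1/K$ for all $a$ and $I$. On $\Omega$ we have
$|\hat R_x(e_a,e_b)|\lesssim g^{1/3}$. So the exceptional event of
Lemma~\ref{lem:split} contributes $O(g^{-1/10})$. Insert \eqref{e:split} in both
factors, and average over the $x_I$ given $Y'$.

Products of two diagonal terms with the same arc contribute
$O(\mathsf E^2/K)$ in total, by \eqref{t:norm}. Products with different arcs
factor. By Lemma~\ref{lem:basic}(a), \eqref{t:add} and \eqref{e:scale}, they
give the first main term. The mean of $\hat G$ in one variable is $O(L^{-2})$.
So any product in which a frame occurs only once, and as an argument of
$\hat G$, is negligible.

There remain the products in which both factors involve the same two arcs.
If $\varphi^{(j)}$ is the spherical function with eigenvalue $\lambda_j$, then
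\begin{equation}\label{e:schur}
 \E_x\psi_j(xw)\psi_k(xw')=\delta_{jk}\varphi^{(j)}(w,w').
\end{equation}
The eigenvalues with $|\lambda_j-1/4|>g^{-1/10}$ contribute
$\lesssim g^{6/5}L^{-4}$ to $\sum_j|\alpha_j-\zeta|^{-2}$. For the others we may
replace $\varphi^{(j)}$ by $\varphi_0$. Then \eqref{t:add} gives the second
main term.

If the two pairs are more than $\ell_0$ apart, they are already attached to
independent frames, by Lemma~\ref{lem:closing}(a). The formula then follows
directly from Lemma~\ref{lem:basic}(a) or \eqref{e:schur}.
\end{proof}

In particular, for any $\zeta$ in the compact set,
\begin{equation}\label{e:E}
 \mathsf E^2\le C\bigl(1+\E'|s(\zeta)|^2\bigr).
\end{equation}

\subsection{Loop equations}

\begin{proposition}\label{prop:loop}
We have
\begin{equation}\label{e:loop}
 \E'\Bigl[\bigl(s(\zeta)^2-\zeta+s'(\zeta)\bigr)F
 +2\sum_kF_k\,\partial_{\zeta_k}s[\zeta,\zeta_k]\Bigr]=O(g^{-c}\mathsf E^2).
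\end{equation}
\end{proposition}
\begin{proof}
Differentiating \eqref{t:c} at $\tau=0$ gives
\[
 \partial_\tau\mathsf D=\mathcal L(R)-\tr(\dot WR\dot WR).
\]
Here $\mathcal L$ is a linear functional of norm $\lesssim1$, coming from the
motion of the sources. It depends only on the annulus and on $z$. The same
identity holds for $\kappa\varphi_\nu$. By reflection,
$\tr(\dot W\varphi_\nu)=0$. Therefore
\begin{equation}\label{e:L}
 \mathcal L(\varphi_\nu)=\kappa\tr(\dot W\varphi_\nu\dot W\varphi_\nu).
\end{equation}

Put $\mathsf a=\tr(\dot W\varphi_0\dot W\varphi_0)$. On solutions, the form of
$\dot W$ is $\pm\int_\gamma(\partial_tu\,\partial_\rho u'
+\partial_\rho u\,\partial_tu')\,dt$. Hence $\mathsf a$ is a positive multiple
of $\sum_\xi\xi^2h_0(\xi)h_1(\xi)$, summed over the frequencies of the core.
Here $h_0$ and $h_1$ are the Fourier transforms of $\varphi_0$ and
$\partial_\rho\partial_{\rho'}\varphi_0$ along a geodesic of $\HH$. They are
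nonnegative, real analytic and not identically zero. So $\mathsf a\asymp\ell$.

Let $\mathcal C$ be the union of the twist orbits of the pairs $(Y,\gamma)$
with $Y\in\Omega$ and $\gamma$ clear. By Lemma~\ref{lem:stable}, all its
surfaces are mixing, and $R$ is bounded on their collars. So $\mathcal C$
differs from $\{Y\in\Omega\}$ by a set of measure $O(g^{-0.9})$.
By \eqref{g:invariance} and \eqref{e:ds},
\[
 0=\int_{\mathcal C}\partial_\tau(\mathsf DF)
  =\int_{\mathcal C}\Bigl[\bigl(\mathcal L(R)-\tr(\dot WR\dot WR)\bigr)F
   -\mathsf D(\zeta)\sum_kF_k\,\partial_{\zeta_k}\mathsf D(\zeta_k)\Bigr].
\]
Multiply by $\A^2L^{-4}\asymp g^{2/3}$. Each term is an integral over points
near at most two times of $\gamma$. So Lemma~\ref{lem:closing}(b) replaces
$\mu_Y$ by a uniform frame, with total error $O(g^{-1/5})$.

Put $\varrho=s(\zeta)-\sqrt\zeta$. By Lemma~\ref{lem:basic}(a), \eqref{e:scale}
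and \eqref{e:L}, the term $\mathcal L(R)$ becomes
$-2\mathsf a\sqrt\zeta\,\varrho$. By Lemma~\ref{lem:cov} and
$\tr(\dot W\varphi_0)=0$, the term $\tr(\dot WR\dot WR)$ becomes
$\mathsf a(\varrho^2+s')$. Likewise $\mathsf D(\zeta)\mathsf D(\zeta_k)$
becomes $2\mathsf a\,s[\zeta,\zeta_k]$. Derivatives of these estimates are
obtained by elliptic regularity and Cauchy's formula. Since
$\varrho^2+2\sqrt\zeta\,\varrho=s^2-\zeta$, the proposition follows.
\end{proof}

\subsection{Identification of the limit}

We use the following theorem of Bourgade and Huang \cite[Theorem~1.11]{BH}.
Let $\sa$ be a random Nevanlinna function whose measure is a sum of unit atoms,
and whose values have finite moments of all orders. Suppose that the left side
of \eqref{e:loop}, written for $\sa$, vanishes for every product
$F=\prod_k\sa(\zeta_k)$. Then the atoms form the Airy$_1$ process.

\begin{proof}[Proof of Theorem~\ref{thm:green}]
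\emph{Moments.}
Write $s=s(\zeta)$, and take $F=\bar s^2|s|^{2p-2}(U^2+|s|^2)^{-p}$ with
$U\ge1$. Then $|s||\nabla F|\le C_p|F|$. So \eqref{e:loop} bounds
$\E'|s|^2|F|$ by $C_p\E'(1+|s|)|F|+O(g^{-c}\mathsf E^2)$. It follows that
\[
 \E'\frac{|s|^{2p+2}}{(1+|s|^2/U^2)^p}\le C_p+O_{p,U}(g^{-c}\mathsf E^2).
\]
With $p=U=1$, this and \eqref{e:E} give $\mathsf E=O(1)$. With $U$ large, it
shows that $|s|^2$ is asymptotically uniformly integrable. It also shows that
every subsequential limit $\sa$ has all moments finite. Such a limit satisfies
\eqref{e:loop} with zero error, first for bounded $F$ and then for polynomials.
Its atoms are therefore the Airy$_1$ process.

\emph{Normalization.}
Take $\zeta=iy$ with $y$ large, and $F=\overline{\sa^2-\zeta}$. We have
$|\sa'|\le|\sa|/y$ and $|\partial_{\zeta'}\sa[\zeta,\zeta']|\le|\sa|/y^2$ at
$\zeta'=\bar\zeta$. Hence $\E|\sa^2-\zeta|^2\le C\E|\sa|^2/y^2$, and so
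$\E|\sa^2-\zeta|^2\le C/y$. Since $|\sa+\sqrt\zeta|\ge\sqrt{y/2}$, we conclude
that $\sa(iy)-\sqrt{iy}\to0$. Thus $\sa$ has no linear term and is given by
\eqref{i:s}. In particular, the tails of $\sum_j|\alpha_j-\zeta|^{-2}$ are
uniformly small in probability.

By \cite[Theorem~1.1 and (1.3)]{HSW}, the expected number of $j\ge1$ with
$\alpha_j\ge0$ converges to $\E\#\{\ai_j\ge0\}$. By Fatou's lemma on bounded
intervals, no point escapes to $+\infty$. Hence $(\alpha_j)_{j\ge1}$ converges
to $(\ai_j)$, jointly with $s$.

\emph{Eigenfunctions.}
Choose uniform frames $x^a$ over the points $y_a$. Split each with
Lemma~\ref{lem:split}, using $K$ equal arcs and the source $e_o$. By the law of
large numbers, each diagonal sum in \eqref{e:split} is
$s(\zeta)-\sqrt\zeta+o(1)$. Put
$\theta^a_{jI}=\langle\psi_j(x^a_I\cdot),e_{o,I}\rangle$. Then
\[
 M^g(\zeta)_{ab}=s(\zeta)\delta_{ab}+\sum_j\frac1{\alpha_j-\zeta}
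 \sum_{(a,I)\ne(b,J)}\theta^a_{jI}\theta^b_{jJ}+o(1)
\]
in probability. The term $j=0$ is negligible. By \eqref{e:schur}, the terms
with $j>j_0$ have conditional variance at most
$C\sum_{j>j_0}|\alpha_j-\zeta|^{-2}$.

For $1\le j\le j_0$, the variables $\theta^a_{jI}$ are centred and independent
for different $(a,I)$, given $Y'$. By \eqref{e:schur} and \eqref{t:add}, their
covariances sum over $I$ to $\delta_{jk}+o(1)$. We also have
$\psi_j(y)^2\le(1+\alpha_j^2)\Ima\hat G(y,y;i)$. Since $\mathsf E=O(1)$, the
fourth moments of the $\psi_j$ are tight. Hence the fourth moments of the
$\theta^a_{jI}$ sum to $O(1/K)$ in probability. By Lyapunov's theorem, the sums
$\sum_I\theta^a_{jI}$ converge to independent standard Gaussians, independent
of the spectrum. Also $\sum_I(\theta^a_{jI})^2\to1$.

This gives \eqref{i:M} for nonreal $\zeta$. Since $M^g$ is a matrix Nevanlinna
function with poles among the $\alpha_j$, the convergence extends to the real
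points that are not limiting poles.
\end{proof}

\section{Cusps and exceptional eigenvalues}\label{sec:cusps}

Fix $n$. Conformally, $X=Y\setminus\{y_1,\ldots,y_n\}$, and we give $Y$ its own
hyperbolic metric. In the disc centred at a puncture, write
$q=e^{2\pi i(\theta+iy)}$. The metrics of the disc and of the punctured disc
are
\begin{equation}\label{c:metrics}
 \frac{4\pi^2(d\theta^2+dy^2)}{\sinh^2(2\pi y)}\qquad\text{and}\qquad
 \frac{d\theta^2+dy^2}{y^2}.
\end{equation}
At large distance $d$ from the centre, $y\sim e^{-d}/\pi$ and their ratio is
$1+O(e^{-2d})$. Let $dV$ be the difference of their area forms. It has total
mass $2\pi$, and $0\le dV\le\frac43\pi^2\,d\theta\,dy$.

We use the Ahlfors--Schwarz lemma in the following form \cite{Yau}. If a
complete metric has curvature $-1+O(\epsilon)$, its ratio to the hyperbolic
metric in the same conformal class is $1+O(\epsilon)$.

\subsection{The law of the punctures}

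\begin{lemma}\label{lem:fill}
Under $\PP_{g,n}$, the law of $(Y,y_1,\ldots,y_n)$ is within $o(1)$ in total
variation of the law in Theorem~\ref{thm:green}.
\end{lemma}
\begin{proof}
Let $\mathcal G$ be the event that $Y$ has systole at least $\epsilon$ and that
the balls $B(y_a,\rho)$ are embedded and disjoint. Let $\rho$ tend to infinity
slowly. We claim that both laws give $\mathcal G$ probability
$1-O(\epsilon^2)-o(1)$. For the closed model, this follows from
Lemma~\ref{lem:regular} and its proof.

Under $\PP_{g,n}$, the integration formula and volume estimates of
\cite{Mir13} give two bounds. A geodesic shorter than $2\epsilon$ occurs with
probability $O(\epsilon^2)$. A pair of pants containing a cusp and having
bounded boundary length occurs with probability $O(1/g)$. So, with high
probability, the cusps have disjoint embedded neighborhoods bounded by
arbitrarily long horocycles. Interpolate between the metrics \eqref{c:metrics}
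near these horocycles, as Brooks does \cite{Brooks}. The Ahlfors--Schwarz lemma
then gives the claim.

It remains to show that the relative density of the two laws is asymptotically
constant on $\mathcal G$. The cotangent space at $X$ consists of quadratic
differentials on $Y$ with at most simple poles at the $y_a$. Its norm is that
of $Y$, weighted by $1-v$, where $v=1-dA_Y/dA_X\in[0,1]$. Take an orthonormal
basis of the holomorphic quadratic differentials on $Y$. Add the Poincar\'e
series of $dq^2/q$ at each $y_a$. Up to a constant, the density is the
reciprocal of the weighted Gram determinant of this basis. If $\Pi$ is the
Bergman projection of $Y$, this determinant is
$\det(1-v^{1/2}\Pi v^{1/2})$ times the determinant of an $n\times n$ Schur
complement.

Take any sequence in $\mathcal G$ with $\rho\to\infty$. By the Schwarz lemma,
$v$ converges near each $y_a$ to its disc model. We have
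$\int(dA_X-dA_Y)=2\pi n$, and the models account for all this mass. So the
integral of $v$ away from the punctures tends to zero.

The Bergman kernel of $\HH$ and the differential $dq^2/q$ both decay like
$e^{-2d}$. A ball of radius $d$ contains $O_\epsilon(e^d)$ lifts of a point.
So $\Pi$ has a bounded kernel that converges near each $y_a$ to that of the
disc. The Poincar\'e series converge to $dq^2/q$, with tails small in $L^1$ and
hence in $L^2$. Thus $v^{1/2}\Pi v^{1/2}$ converges in trace norm to $n$ copies
of the disc operator, whose norm is less than one. The Schur complement
converges to its positive disc value as well. The limit of the determinant is
positive and depends only on $n$.
\end{proof}

\subsection{A puncture as a perturbation of rank one}

\begin{proposition}\label{prop:puncture}
Let $(Y,y_1,\ldots,y_n)$ be as in Theorem~\ref{thm:green}, and fix $t\ge0$.
With probability tending to one,
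\[
 N_t(X)=\#\{j\ge1:\alpha_j>t\}+\ind\bigl(M^g(t)+\sqrt t\,I\bigr).
\]
\end{proposition}
\begin{proof}
Put $\nu=\sqrt t/L$, $z=1/4-\nu^2$ and $\epsilon=g^{-0.8}=o(L^{-2})$.
By Lemma~\ref{lem:regular}, the balls $B_a=B(y_a,0.4\log g)$ are embedded and
disjoint with high probability.

\emph{Comparison of metrics.}
Interpolate between the metrics \eqref{c:metrics} in the outer unit shell of
each $B_a$. The resulting metric has curvature $-1+O(\epsilon)$. So the metric
of $X$ is $e^{2u}$ times it, with $|u|\le C\epsilon$. For $y\ge1$ we have
$y^2(\partial_\theta^2+\partial_y^2)u=e^{2u}-1$. The maximum principle improves
the bound there to $C\epsilon y^{-1/2}$.

The Dirichlet integral is conformally invariant, and $H^1(X)=H^1(Y)$ by
Hardy's inequality. Hence $N_t(X)+1$ lies between the Morse indices of
\[
 Q^\pm(f)=\int_Y\bigl(|\nabla f|^2-z^\pm f^2\bigr)
 -z\sum_a\int_{B_a}f^2\bigl(1\pm C\epsilon y^{-1/2}\one_{y\ge1}\bigr)dV,
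 \qquad z^\pm=z\pm C\epsilon .
\]

\emph{Removing the continuous spectrum.}
Let $f_0$ be the constant Fourier mode of $f$ in one of the regions $y\ge1$,
and put $b=f_0(1)$. Write $f_0=y^{1/2}h(\log y)$. This mode contributes to
$Q^\pm$ the amount
\[
 \int_0^\infty\bigl(h'^2+\nu^2h^2+O(\epsilon e^{-u/2})h^2\bigr)du-\tfrac12b^2 .
\]
This form is positive when $b=0$, and its infimum for given $b$ is
$(\nu-\frac12+O(\epsilon))b^2$. Without the term in $dV$, the infimum would be
$-(c_0+O(L^{-2}))b^2$, for a constant $0<c_0<1/4$.

So $Q^\pm$ has the same index as $\int_Y(|\nabla f|^2-z^\pm f^2)-\|Jf\|^2$.
Here $\|Jf\|^2$ is the sum over the punctures of
\[
 \bigl(\tfrac14+O(L^{-2})\bigr)\int_{B_a}|f-f_0\one_{y\ge1}|^2dV
 +\bigl(\tfrac12-c_0-\nu+O(L^{-2})\bigr)f_0(1)^2 .
\]
By the inertia formula for Schur complements, this index equals
\begin{equation}\label{c:inertia}
 \#\{j\ge0:\lambda_j<z^\pm\}
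 +\#\{\text{eigenvalues of }JG(z^\pm)J^*\text{ above }1\}.
\end{equation}

\emph{The model operator.}
Let $J_0$ be the version of $J$ for one puncture in $\HH$, with $\nu=0$ and no
error terms. Put $\mathsf B=J_0H_0J_0^*$. On nonconstant Fourier modes, Hardy's
inequality gives
\[
 \int\bigl(|\nabla f|^2-\tfrac14y^{-2}f^2\bigr)d\theta\,dy
 \ge4\pi^2\int f^2d\theta\,dy\ge12\|J_0f\|^2 .
\]
So $\mathsf B\le1/13$ on these modes. On radial functions, $\mathsf B$ is
compact and has a positive kernel.

Let $f_*=y^{1/2}$ for $y\le1$, extended continuously to $y\ge1$ as a radial
solution on the disc. Put $\sigma_*=J_0^*J_0f_*$. Then
$(\Delta-1/4)f_*=\sigma_*$. At infinity $f_*\sim e^{-d/2}/\sqrt\pi$ and
$H_0\sim e^{-d/2}/2$, whereas $\varphi_0\asymp de^{-d/2}$. Therefore
\begin{equation}\label{c:critical}
 f_*=H_0\sigma_*,\qquad \langle\sigma_*,\varphi_0\rangle=2/\sqrt\pi .
\end{equation}
By the Perron--Frobenius theorem, $1$ is the top eigenvalue of $\mathsf B$.
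It is simple and isolated, with eigenvector $J_0f_*$.

\emph{First-order perturbation.}
We claim that $JG(z^\pm)J^*$ differs from $n$ copies of $\mathsf B$ by
$O(1/L)$ in probability. Truncating $J_0$ to $B_a$ costs $\lesssim g^{-0.4}$,
and the term in $\nu$ costs $O(1/L)$. For nonreal $\zeta$, the kernel
$G-\delta_{ab}H_0$ on $B_a\times B_b$ has Hilbert--Schmidt norm $O(1/L)$ in
probability, relative to the finite measure defining $J_0$. This follows from
$\mathsf E=O(1)$. The bound passes to $z^\pm$ by the argument for \eqref{e:CS}.
The constant there is tight, since $t$ is almost surely not one of the $\ai_j$.

So only $n$ eigenvalues are close to $1$. Up to $O(L^{-2})$ and the truncation
error, their deviations from $1$ are the eigenvalues of the matrix
\[
 \|J_0f_*\|^{-2}\bigl(\langle\sigma_*^a,(G(z^\pm)-\delta_{ab}H_0)\sigma_*^b\rangle
 -\nu\delta_{ab}\bigr)_{a,b},
\]
where $\sigma_*^a$ is $\sigma_*$ placed in $B_a$. By the mean value property,
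\eqref{i:kappa} and \eqref{c:critical}, the matrix in parentheses equals
\[
 -\frac4\pi\frac{L^2}{\A}M^g(t)-\frac{\sqrt t}LI+o(L^{-1})
 =-\frac1L\bigl(M^g(t)+\sqrt t\,I+o(1)\bigr).
\]
Its limit $M_n(t)+\sqrt t\,I$ is almost surely invertible, because its
determinant is a nonzero polynomial in $\xi_1,\ldots,\xi_n$. So, with high
probability, both choices of sign in \eqref{c:inertia} give the stated value
plus one.
\end{proof}

Theorem~\ref{thm:law} follows from Theorem~\ref{thm:green},
Lemma~\ref{lem:fill} and Proposition~\ref{prop:puncture}.

\subsection{The probability of Selberg's bound and the one-third law}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
The formula for $p_n$ is the case $t=0$ of Theorem~\ref{thm:law}. The event
$\ai_1<0$ has probability strictly between zero and one. Put $c_j=-1/\ai_j$.
Then
\[
 -M_n(0)=-\sa(0)I+\sum_jc_j(\xi_j\xi_j^{\mathsf T}-I).
\]
Condition on an Airy configuration with $\ai_1<0$. We have $\sum c_j=\infty$
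and $\sum c_j^2<\infty$. Choose $j_0$ large. With positive probability,
$\xi_1,\ldots,\xi_{j_0}$ are all very small and the rest of the series has norm
at most one. Then $M_n(0)$ is positive definite. Hence $p_n>0$. Since $M_n$ is
a principal submatrix of $M_{n+1}$, the sequence $p_n$ is nonincreasing.

It remains to prove that $n^{-1}\ind M_n(0)\to1/3$ in probability. Consider the
spectral distribution of $-n^{-1/3}M_n(0)$, given the $\ai_j$. The terms with
$j\le\epsilon n$ contribute a matrix of rank at most $\epsilon n$ and a scalar
of size $O(\epsilon^{1/3})$. The terms with $j\ge n/\epsilon$ have expected
normalized Hilbert--Schmidt norm $O(\epsilon^{1/6})$. To the remaining terms we
apply the Marchenko--Pastur theorem \cite{MP}, using
$c_j\sim(3\pi j/2)^{-2/3}$. Now let $\epsilon\to0$. The spectral distribution
converges to a law $\mu$, whose Cauchy transform
$w(\theta)=\int(\theta-u)^{-1}d\mu(u)$ satisfies
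\[
 \theta=\frac1w+\int_0^\infty\Bigl(\frac1{x-w}-\frac1x\Bigr)
 \frac{\sqrt x}\pi\,dx=\frac1w-\sqrt{-w}\qquad(\Ima\theta>0).
\]

As $\theta\to0$, this equation forces $w$ to stay bounded. So $\mu$ has no atom
at zero. The limit of $w$ satisfies $(-w)^{3/2}=-1$ and $\Ima w\le0$. Hence
$w(0)=e^{-i\pi/3}$. On the positive imaginary axis,
\[
 \int\arg(\theta-u)\,d\mu(u)=\Ima\Bigl(-\log w+\tfrac13(-w)^{3/2}\Bigr).
\]
Indeed, both sides have derivative $\operatorname{Re}w$ along the axis, and
both tend to $\pi/2$ at infinity. Letting $\theta\to0$ gives
$\pi\mu((0,\infty))=\pi/3$. This proves \eqref{i:third}, and hence also
$p_n\to0$.
\end{proof}

\end{document}
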